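\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Construction}[Definition]{Construction}
\newtheorem{Question}[Definition]{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{Corollaryx}{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

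\begin{document}

\title{Algebraic hyperbolicity of quasi-projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex quasi-projective surface which is algebraically hyperbolic modulo a proper closed subset is of log general type. This settles one implication of the geometric Lang--Vojta conjecture in dimension two. The new cases have log Kodaira dimension zero and include the smooth locus of every singular K3 surface. For these we construct curves whose Euler characteristic is negligible compared with their degree, by lifting reducible curves and inseparable morphisms from positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the Enriques classification and the work of Green--Griffiths \cite{GG} and Mori--Mukai \cite{MM} on K3 surfaces, a complex projective surface which is algebraically hyperbolic in the sense of Demailly \cite{Dem} is of general type. The notion was extended to pairs in \cite{Chen}. Let $X$ be a smooth complex projective variety, $D$ a reduced simple normal crossing (SNC) divisor and $A$ an ample divisor. For an integral curve $C\not\subset D$ with normalisation $\nu:C^\nu\to X$, put
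\[
e_D(C)=2g(C^\nu)-2+|\nu^{-1}(D)|.
\]
The pair $(X,D)$ is \emph{pseudo-algebraically hyperbolic} if there are $\varepsilon>0$ and a closed subset $Z\subsetneq X$ such that
\[
e_D(C)\geq\varepsilon\, A\cdot C\quad\text{for all integral curves } C\not\subset Z\cup D,
\]
and \emph{algebraically hyperbolic} if one can take $Z=\emptyset$. The geometric form of the conjectures of Lang and Vojta \cite{Lang,Vojta} predicts that $(X,D)$ is pseudo-algebraically hyperbolic if and only if $K_X+D$ is big. In this paper we prove the ``only if'' part for all surfaces.

\begin{thmA}
Let $X$ be a smooth complex projective surface and $D$ a reduced SNC divisor on $X$. If $(X,D)$ is pseudo-algebraically hyperbolic, then $K_X+D$ is big.
\end{thmA}

If $\kappa(K_X+D)$ is $-\infty$ or $1$, then $X$ is covered by curves with $e_D\leq0$, by Keel--McKernan \cite{KMc} and Kawamata \cite{Kaw} respectively. The case $\kappa(K_X+D)=0$ was, as far as we know, open. Here such curves need not exist: there are none if $X$ is the Kummer surface of a simple abelian surface and $D$ is the sum of the sixteen exceptional curves. The known existence results concern affine lines on certain log K3 surfaces \cite{CZ}, and curves of every genus and unbounded degree on projective K3 surfaces \cite{CGL}. The latter do not in general come with a bound on their intersection with a given configuration of $(-2)$-curves, which is what Theorem A requires.

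The minimal model program reduces Theorem A to two existence statements. The first treats singular K3 surfaces, with no assumption on the singularities, the Picard rank or the position in moduli.

\begin{thmB}
Let $X$ be a complex projective K3 surface and $L$ a big and nef divisor which is not ample. There are a constant $c$ and unramified morphisms $f_n:C_n\to X$ from smooth curves, with at most three points in each fibre, such that $d_n=\deg f_n^*L$ tends to infinity and
\[
g(C_n)\leq c\sqrt{d_n},\qquad \deg f_n^*E\leq c\sqrt{d_n}
\]
for every integral curve $E\subset X$ with $L\cdot E=0$.
\end{thmB}

The second treats pairs with non-zero boundary.

\begin{thmC}
Let $Y$ be a complex klt del Pezzo surface of Picard rank one and $\Delta$ a reduced divisor such that $(Y,\Delta)$ is log canonical and $K_Y+\Delta\equiv0$. Let $\Sigma\subset Y$ be finite and $Z\subsetneq Y$ closed. There are morphisms $f_n:C_n\to Y\setminus\Sigma$ from smooth curves, with $f_n(C_n)\not\subset Z\cup\Delta$, such that $g(C_n)$ and $|f_n^{-1}(\Delta)|$ are bounded and $\deg f_n^*\Delta$ tends to infinity.
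\end{thmC}

Let us outline the two proofs. For Theorem B we reduce to a characteristic in which the Picard rank jumps, and lift a union of curves whose classes do not lift separately. This strategy is due to Bogomolov--Hassett--Tschinkel \cite{BHT} and was developed in \cite{LL,CGL}. The reductions we need exist by \cite{SSTT,Tayou}. What we add is the choice of the curves: we take a shortest new vector in the Picard lattice, and an effective class of least degree above it. The Hodge Index Theorem then bounds both the genus of this class and its intersection with the curves orthogonal to $L$. All the components we use are smooth, so the argument applies even if the reduction is uniruled.

For Theorem C we compose a general ample curve with Frobenius, which raises the degree without changing the genus or the number of boundary points, as in Mori's work \cite{Mori}. We show that the resulting morphism becomes unobstructed once each of its contact orders with $\Delta$ is relaxed by an amount independent of the characteristic. It therefore lifts to characteristic zero.

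Theorem A has the following consequence in arbitrary dimension.

\begin{Corollaryx}
If $(W,D)$ is an algebraically hyperbolic pair, then every integral closed surface in $W\setminus D$ has a resolution of log general type.
\end{Corollaryx}

Pacienza--Rousseau \cite{PR} proved that $(X,D)$ is algebraically hyperbolic whenever $X\setminus D$ is Kobayashi hyperbolic and hyperbolically embedded in $X$. We therefore also obtain the following.

\begin{Corollaryx}
Let $X$ and $D$ be as in Theorem A. If $X\setminus D$ is hyperbolic and hyperbolically embedded in $X$, then $K_X+D$ is big.
\end{Corollaryx}

We do not address the converse of Theorem A. Nor do we determine which surfaces are covered by curves with $e_D\leq 0$; see Question \ref{q:cover}.

\medskip
\noindent\textbf{Notation.} A \emph{smooth curve} is always connected and projective. We identify line bundles on a K3 surface with their numerical classes.

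\section{Deformations and lifting of curves}

It is convenient to work with morphisms rather than their images, and to allow the boundary to contain isolated points.

\begin{Definition}
Let $Y$ be an integral complex projective surface, $H$ an ample divisor and $T\subsetneq Y$ a closed subset. For a non-constant morphism $f:C\to Y$ from a smooth curve with $f(C)\not\subset T$, put
\[
e_T(f)=2g(C)-2+|f^{-1}(T)|.
\]
We say that $(Y,T)$ \emph{satisfies} (N) if for every $\varepsilon>0$ and every closed subset $Z\subsetneq Y$ there is such an $f$ with $f(C)\not\subset Z$ and $e_T(f)<\varepsilon\deg f^*H$. This does not depend on $H$.
\end{Definition}

\begin{Lemma}\label{lem:N}
Let $h:Y'\to Y$ be a surjective morphism of integral projective surfaces and $T\subsetneq Y$ a closed subset.
\begin{enumerate}
\item If $(Y',h^{-1}(T))$ satisfies \textup{(N)}, then so does $(Y,T)$.
\item If $h$ is birational and $(Y,T)$ satisfies \textup{(N)}, then so does $(Y',T')$ for every closed $T'\subset h^{-1}(T)$.
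\item An SNC pair $(X,D)$ satisfying \textup{(N)} is not pseudo-algebraically hyperbolic.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $H$ and $H'$ be ample on $Y$ and $Y'$. As $h^*H$ is big, $mh^*H-H'$ is linearly equivalent to an effective divisor for some $m>0$. If $f(C)$ is not contained in this divisor, then $m\deg(h\circ f)^*H\geq\deg f^*H'$, which gives (1).

For (2), a morphism $f:C\to Y$ whose image meets the locus over which $h$ is an isomorphism lifts to $f':C\to Y'$. We have $e_{T'}(f')\leq e_T(f)$, and $m\deg f'^*H'\geq\deg f^*H$ if $mH'-h^*H$ is ample.

For (3), if $f$ has degree $m$ onto its image $\Gamma$, then $e_D(f)\geq m\,e_D(\Gamma)$ by the Riemann--Hurwitz formula, while $\deg f^*A=m\,A\cdot\Gamma$.
\end{proof}

Both of our constructions return from positive characteristic in the following way.

\begin{Construction}\label{con:R}
Let $B\subset\CC$ be a finitely generated subring which is smooth over $\ZZ$, and let $b$ be a point of $\Spec B$ with values in $k=\overline\FF_p$. We denote by $R_b$ the completion of the strict henselisation of $B$ at $b$. It is a power series ring over the Witt vectors $W(k)$ and contains $B$. Its fraction field has the cardinality of the continuum, so the inclusion $B\subset\CC$ extends to an embedding $R_b\subset\CC$. We fix one. For a $B$-scheme $\mathcal X$, any family of curves in $\mathcal X_{R_b}$ then gives by base change a curve in the original complex variety $\mathcal X_\CC$.
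\end{Construction}

The following is a form of the usual lifting argument for curves on K3 surfaces, cf.\ \cite{BHT,LL,CGL}. We include the proof, as we need it without any restriction on the special fibre.

\begin{Proposition}\label{prop:lift}
Let $R$ be a complete Noetherian local $W(k)$-algebra with residue field $k=\overline\FF_p$, and let $\mathcal X\to\Spec R$ be a smooth projective family of K3 surfaces with special fibre $X_0$. Let $f_0:C_0\to X_0$ be an unramified morphism from a connected projective nodal curve, and put $\beta=\OO_{X_0}(f_{0*}C_0)$. Assume that
\begin{enumerate}
\item $\beta$ extends to $\mathcal X$, and
\item $p$ does not divide $\beta\cdot A$ for some $A\in\Pic(X_0)$.
\end{enumerate}
Then $f_0$ extends to a morphism $\mathcal C\to\mathcal X$ from a flat projective curve over $R$.
\end{Proposition}

\begin{proof}
Let $P=W(k)[[t_1,\ldots,t_{20}]]$ be the universal deformation ring of $X_0$. The locus to which $\beta$ extends is defined by one element $s\in P$, by \cite[\S1]{Del}. The class $c_1(\beta)\in\HH^1(X_0,\Omega^1)$ is non-zero, since its product with $c_1(A)$ is $\beta\cdot A$ modulo $p$. The obstruction to extending $\beta$ along a first order deformation $\xi\in\HH^1(X_0,T_{X_0})$ is $\xi\cup c_1(\beta)$, which is non-zero for some $\xi$ by Serre duality. Hence $s$ has a non-zero linear term modulo $p$.

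The morphism $f_0$ is \'etale locally the inclusion of a Cartier divisor. Its normal sheaf is therefore the line bundle
\[
N=\omega_{C_0}\otimes f_0^*\omega_{X_0}^{-1}\cong\omega_{C_0},
\]
and its cotangent complex is $N^\vee[1]$. The deformations of $f_0$ over the universal deformation of $X_0$ have relative tangent space $\HH^0(N)$, obstruction space $\HH^1(N)$ and no infinitesimal automorphisms \cite[III.2]{Ill}. These spaces have dimensions $g=p_a(C_0)$ and $1$. The deformation ring thus has the form
\[
P[[y_1,\ldots,y_g]]/(\Phi)
\]
with $\Phi$ in the maximal ideal.

For a deformation $f$ of $f_0$ over an Artinian base, the sheaf $f_*\OO$ is flat over the base, hence perfect, and its determinant extends $\beta$. Therefore $s\in(\Phi)$. As $s$ does not lie in the square of the maximal ideal, we get $(\Phi)=(s)$.

By (1), the classifying map $P\to R$ kills $s$. Sending the $y_i$ to zero now gives a formal deformation of $f_0$ over $R$. Since $f_0$ is finite and $\mathcal X$ is projective, it is algebraisable by Grothendieck's Existence Theorem.
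\end{proof}

\section{Curves of small genus on K3 surfaces}

The arithmetic input to Theorem B is the following result. It was proved by Shankar--Shankar--Tang--Tayou \cite{SSTT} for surfaces with potentially good reduction everywhere, and by Tayou \cite{Tayou} in general.

\begin{Theorem}\label{thm:jump}
Let $X$ be a K3 surface over a number field. There are infinitely many primes of good reduction at which the geometric Picard rank of the reduction is larger than that of $X$.
\end{Theorem}

For the rest of this section let $X$ and $L$ be as in Theorem B, and put $\Lambda=\Pic(X)$. Recall that $L$ is semiample. The integral curves orthogonal to $L$ are $(-2)$-curves, and they form a finite non-empty set. We fix one of them, $E_0$, and a very ample divisor $A$.

Choose a finitely generated subring $B\subset\CC$, smooth over $\ZZ$, and a smooth projective family of K3 surfaces $\mathcal X\to\Spec B$ with $\mathcal X_\CC=X$. After enlarging $B$, we may assume that all classes in $\Lambda$ extend to $\mathcal X$, that $A$ is very ample and $L$ is semiample on every fibre, and that $6A^2$ is invertible in $B$. For every geometric fibre $X_0$ we then have an isometric inclusion $\Lambda\subset\Pic(X_0)$.

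Put $\alpha=L/\sqrt{L^2}$. Every $\gamma\in\Pic(X_0)$ has an orthogonal decomposition
\[
\gamma=x(\gamma)\alpha+w(\gamma)+v(\gamma),\qquad w(\gamma)\in\Lambda_\RR\cap\alpha^\perp,\quad v(\gamma)\in\Lambda_\RR^\perp .
\]
By the Hodge Index Theorem $\alpha^\perp$ is negative definite. Writing $|u|=\sqrt{-u^2}$ for $u\in\alpha^\perp$, we have
\begin{equation}\label{eq:square}
\gamma^2=x(\gamma)^2-|w(\gamma)|^2-|v(\gamma)|^2 .
\end{equation}
Since $L$ is nef, effective classes have $x\geq0$. By Riemann--Roch, a class with $\gamma^2\geq-2$ and $x(\gamma)>0$ is effective.

Let $\rho>0$ be the covering radius of $\Lambda\subset\Lambda_\RR$ for the Euclidean norm $(x^2+|w|^2)^{1/2}$. It does not depend on $X_0$. If $|v(\gamma)|\leq\lambda$ for some $\lambda>0$, we can add an element of $\Lambda$ to $\gamma$ so that its projection to $\Lambda_\RR$ lies within $\rho$ of $(\lambda+2\rho)\alpha$. Then
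\begin{equation}\label{eq:translate}
\lambda+\rho\leq x(\gamma)\leq\lambda+3\rho,\qquad |w(\gamma)|\leq\rho,\qquad\gamma^2>0,
\end{equation}
where the last inequality follows from \eqref{eq:square}. In particular $\gamma$ is effective.

We first find reductions in which all the new classes are long.

\begin{Lemma}\label{lem:long}
For every $\lambda_0>0$ there are a prime $p$ and a point $b\in(\Spec B)(\overline\FF_p)$ whose fibre $X_0$ satisfies $\Pic(X_0)\neq\Lambda$ and
\[
|v(\gamma)|>\lambda_0\quad\text{for all }\gamma\in\Pic(X_0)\setminus\Lambda .
\]
\end{Lemma}

\begin{proof}
For classes satisfying \eqref{eq:translate} with $\lambda=\lambda_0$, the numbers $A\cdot\gamma$ and $\gamma^2$ are bounded independently of the fibre. The effective divisors in these classes are therefore parametrised by points of a relative Hilbert scheme of divisors $\mathcal H$ of finite type over $B$.

Consider a connected component of $\mathcal H$ which meets the generic fibre. It contains a divisor on $X$, of some class $\ell\in\Lambda$. The numbers $(\Gamma-\ell)^2$ and $(\Gamma-\ell)\cdot A$ are locally constant functions of $\Gamma\in\mathcal H$, so they vanish on the whole component. By the Hodge Index Theorem, every divisor in the component has class $\ell$.

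The remaining components of $\mathcal H$ map into a proper closed subset of $\Spec B$. Let $U$ be its complement. On every geometric fibre over $U$, all classes with $|v|\leq\lambda_0$ lie in $\Lambda$.

Finally choose a point of $U$ with values in a number field $K$. It extends to a morphism $\Spec\OO_K[1/m]\to U$ for some $m$. The corresponding K3 surface over $K$ has geometric Picard rank at least $\operatorname{rank}\Lambda$. Theorem \ref{thm:jump} now gives a point of $U(\overline\FF_p)$ whose fibre has Picard rank larger than $\operatorname{rank}\Lambda$.
\end{proof}

Let $X_0$ be given by Lemma \ref{lem:long} with $\lambda_0\geq3\rho+2$. The group $v(\Pic(X_0))$ is a non-zero finitely generated subgroup of $\Pic(X_0)_\QQ$, so it has a shortest non-zero vector $v_0$. Put $\lambda=|v_0|$. The lemma shows that $\lambda>\lambda_0$ and that the kernel of $v$ is $\Lambda$.

\begin{Proposition}\label{prop:two}
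There are smooth curves $\Gamma_+,\Gamma_-\subset X_0$ with $v(\Gamma_\pm)=\pm v_0$ and
\[
x(\Gamma_\pm)\geq\lambda-1,\qquad |w(\Gamma_\pm)|^2\leq6\rho\lambda+9\rho^2+2,\qquad g(\Gamma_\pm)\leq E_0\cdot\Gamma_\pm .
\]
\end{Proposition}

\begin{proof}
By symmetry it suffices to construct $\Gamma_+$. The set
\[
\mathcal S=\{\gamma\in\Pic(X_0):\ v(\gamma)=v_0,\ \gamma^2\geq-2,\ x(\gamma)>0\}
\]
consists of effective classes. By \eqref{eq:translate} it contains a class with $x\leq\lambda+3\rho$. Choose $\gamma\in\mathcal S$ for which the pair of positive integers $(L\cdot\gamma,A\cdot\gamma)$ is lexicographically least. Then $x(\gamma)\leq\lambda+3\rho$.

We claim that every member of $|\gamma|$ is integral. Each component $G$ of such a member has $x(G)\geq0$ and $G^2\geq-2$. If $G\notin\Lambda$, then $|v(G)|\geq\lambda$, and \eqref{eq:square} gives
\[
x(G)\geq\sqrt{\lambda^2-2}\geq\lambda-1 .
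\]
As $2(\lambda-1)>\lambda+3\rho$, there is at most one such component, counted with multiplicity. As $v_0\neq0$ there is exactly one, and it satisfies $v(G)=v_0$. Thus $G\in\mathcal S$. The minimality of $\gamma$ gives first $L\cdot G=L\cdot\gamma$ and then $A\cdot G=A\cdot\gamma$. Since $A$ is ample, there are no other components. This proves the claim and the lower bound for $x(\gamma)$.

On a K3 surface in characteristic $p\geq5$, the general member of a complete linear system containing an integral curve is smooth (see \cite{SD} and \cite[Chapter 2, \S3]{Huy}). Let $\Gamma_+\in|\gamma|$ be such a member. By \eqref{eq:square},
\[
|w(\gamma)|^2\leq(\lambda+3\rho)^2-\lambda^2+2=6\rho\lambda+9\rho^2+2 .
\]
It remains to bound the genus. The class $\gamma-E_0$ has the same $v$ and $x$ as $\gamma$ and smaller degree with respect to $A$, so it does not belong to $\mathcal S$. As the lattice is even, this means that $(\gamma-E_0)^2\leq-4$, that is,
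\[
g(\Gamma_+)=\tfrac12\gamma^2+1\leq E_0\cdot\gamma .\qedhere
\]
\end{proof}

We now join these two curves and lift their union.

\begin{proof}[Proof of Theorem B]
Let $b$, $X_0$ and $\Gamma_\pm$ be as above. Since $p\nmid A^2$, there is $j\in\{1,2\}$ such that
\[
\beta=\Gamma_++\Gamma_-+jA
\]
satisfies $p\nmid\beta\cdot A$. We have $v(\beta)=0$, so $\beta\in\Lambda$.

By Bertini's Theorem there is a smooth curve $G\in|jA|$ which is transverse to $\Gamma_+$ and $\Gamma_-$ and misses $\Gamma_+\cap\Gamma_-$. Attach $\Gamma_+$ to $G$ at one of their intersection points, and do the same with $\Gamma_-$. We obtain a chain $C_0$ of three smooth curves, of arithmetic genus
\[
g=g(\Gamma_+)+g(G)+g(\Gamma_-),
\]
and an unramified morphism $f_0:C_0\to X_0$ of class $\beta$ whose fibres have length at most three.

Let $R=R_b$ be as in Construction \ref{con:R}. By Proposition \ref{prop:lift}, $f_0$ extends to $\mathcal C\to\mathcal X_R$. Base change along $R\subset\CC$ gives a morphism $f:C\to X$ of class $\beta$ from a connected nodal curve of arithmetic genus $g$. By properness and semicontinuity, $f$ is unramified and its fibres have at most three points.

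We claim that $C$ is smooth. Otherwise, as $R$ is a domain, the smoothing parameter of one of the two nodes of $C_0$ vanishes in $R$. Say it is the node on $\Gamma_+$. This node is separating, so $\mathcal C$ is the union of two flat curves over $R$, one of which has special fibre $\Gamma_+$. Hence $\OO_{X_0}(\Gamma_+)$ extends to $\mathcal X_R$. The extension restricts to some $\ell\in\Lambda$ on $X$, and comparing intersection numbers as in Lemma \ref{lem:long} gives $\Gamma_+=\ell$ in $\Pic(X_0)$. This contradicts $v(\Gamma_+)\neq0$.

Let $E$ be a $(-2)$-curve on $X$ orthogonal to $L$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:two},
\[
E\cdot\Gamma_\pm=E\cdot w(\Gamma_\pm)\leq M:=\sqrt{2(6\rho\lambda+9\rho^2+2)} .
\]
Since $g(G)\leq2A^2+1$, we conclude that
\[
g(C)\leq2M+2A^2+1,\qquad E\cdot\beta\leq2M+2A\cdot E,\qquad L\cdot\beta\geq2(\lambda-1)\sqrt{L^2}.
\]
Here $\rho$, $A$ and the finitely many curves $E$ do not depend on $b$. The theorem follows by letting $\lambda_0$, and with it $\lambda$, tend to infinity.
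\end{proof}

\section{Frobenius and log Calabi--Yau surfaces}

Let $Y,\Delta,\Sigma,Z$ be as in Theorem C, and let $H$ be a very ample divisor on $Y$. We may assume that $\Sigma$ contains the singular points of $Y$ and of $\Delta$, and that $Z$ contains $\Delta$. Put $Y^\circ=Y\setminus\Sigma$.

We use the following theorem of Campana--P\u{a}un \cite{CP}: if $X$ is a smooth complex projective variety and $D$ is a reduced SNC divisor with $K_X+D$ pseudoeffective, then every torsion-free quotient of $\Omega^1_X(\log D)$ has pseudoeffective determinant.

\begin{Lemma}\label{lem:curve}
There is a smooth curve $C\subset Y^\circ$, transverse to $\Delta$ and not contained in $Z$, such that
\begin{enumerate}
\item $V=\Omega^1_{Y^\circ}(\log\Delta)|_C$ has degree zero and no invertible subsheaf of positive degree, and
\item every invertible subsheaf of $\Omega^1_{Y^\circ}|_C$ has negative degree.
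\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\Omega^{[1]}_Y\subset\Omega^{[1]}_Y(\log\Delta)$ for the reflexive extensions to $Y$. Let $\mu:X\to Y$ be a log resolution, and let $D$ be the sum of the strict transform of $\Delta$ and all the exceptional curves. As $(Y,\Delta)$ is log canonical and $K_Y+\Delta\equiv0$, the divisor $K_X+D$ is pseudoeffective. Intersecting determinants of quotients with $\mu^*H$, we see from the theorem above that $\Omega^{[1]}_Y(\log\Delta)$ is $H$-semistable of degree zero.

In particular a reflexive rank one subsheaf $N\subset\Omega^{[1]}_Y$ has $N\cdot H\leq0$. Suppose that $N\cdot H=0$. As $Y$ is $\QQ$-factorial of Picard rank one, $N$ is numerically trivial. As $Y$ is rational, $N$ is torsion in the class group. The associated cyclic cover $Y'\to Y$ is \'etale in codimension one, so $Y'$ is a klt del Pezzo surface, and it carries a non-zero reflexive $1$-form. Since $Y'$ has quotient singularities, this form extends to a resolution \cite[\S1]{Ste}. This is impossible because $Y'$ is rational.

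Thus $N\cdot H<0$. Since also $K_Y\cdot H<0$, all Harder--Narasimhan slopes of $\Omega^{[1]}_Y$ are negative. By Flenner's theorem \cite{Fle}, a semistable torsion-free sheaf on $Y$ stays semistable on a general curve in $|mH|$ for $m\gg0$. Applying this to $\Omega^{[1]}_Y(\log\Delta)$ and to the Harder--Narasimhan factors of $\Omega^{[1]}_Y$ gives the required curve.
\end{proof}

Let $g=g(C)$, write $\Delta|_C=s_1+\cdots+s_m$, and put
\[
r=6g+2 .
\]
Note that $m\geq1$, as $\Delta$ is ample. Spread out $Y^\circ,\Delta,Z,C$ and the $s_i$ over a ring $B$ as in Construction \ref{con:R}. After localising $B$, we may assume that $Y^\circ$, $\Delta\cap Y^\circ$ and $C$ are smooth over $B$, that the $s_i$ are disjoint sections with $\Delta|_C=\sum s_i$, and that no fibre of $C$ lies in $Z$.

We may also assume that (1) and (2) of Lemma \ref{lem:curve} hold on every geometric fibre. Indeed, a bundle has an invertible subsheaf of degree at least $d$ if and only if it receives a non-zero map from a line bundle of degree $d$. This is a closed condition on the relative Picard scheme $\Pic^d$, which is proper over $B$.

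For every sufficiently large prime $p>r$ there is a point $b$ of $\Spec B$ with values in $k=\overline\FF_p$. We denote the fibres over $b$ by a subscript $0$. Let $F:C'\to C_0$ be the $k$-linear Frobenius morphism with target $C_0$. Then $C'$ is a smooth curve of genus $g$. Let $s_i'$ be the point above $s_i$, put $S=\sum s_i'$, and let
\[
f_0:C'\xrightarrow{\ F\ }C_0\hookrightarrow Y_0^\circ .
\]
We have $f_0^*\Delta_0=pS$. In particular $f_0$ maps the subscheme $(p-r)S$ into $\Delta_0$, and projection to the normal bundle of $\Delta_0$ gives an exact sequence
\begin{equation}\label{eq:modification}
0\longrightarrow\mathcal T\longrightarrow f_0^*T_{Y_0^\circ}\longrightarrow f_0^*\OO(\Delta_0)|_{(p-r)S}\longrightarrow0 .
\end{equation}

The next proof uses the canonical connection on a Frobenius pullback, in the way familiar from bounds on the instability of such bundles, cf.\ \cite{SB}.

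\begin{Proposition}\label{prop:vanishing}
We have $\HH^1(C',\mathcal T)=0$.
\end{Proposition}

\begin{proof}
Choose local coordinates $x,y$ on $Y_0^\circ$ at $s_i$ with $\Delta_0=\{x=0\}$, and a local parameter $t$ at $s_i'$. The bundle $V_0$ has the local frame $e_1=dx/x$, $e_2=dy$. The function $x\circ f_0$ is a unit times $t^p$, and $\mathcal T$ is generated by $t^{p-r}F^*\partial_x$ and $F^*\partial_y$. Hence $\mathcal T^\vee$ is the subsheaf of $F^*V_0$ generated near $s_i'$ by
\[
t^rF^*e_1\quad\text{and}\quad F^*e_2 .
\]
Here $F^*$ denotes the pullback of sections of a vector bundle.

Suppose that $\HH^1(C',\mathcal T)\neq0$. By Serre duality there is a non-zero section $u$ of $F^*V_0\otimes\omega_{C'}$ which near each $s_i'$ has the form
\[
u=(u_1F^*e_1+u_2F^*e_2)\otimes dt,\qquad t^r\mid u_1 .
\]
Let $\nabla$ be the canonical connection on $F^*V_0$, for which the pullbacks of local sections of $V_0$ are horizontal. Write locally $u=\tilde u\otimes\theta$ with $\theta$ a generator of $\omega_{C'}$. The expression $(\tilde u\wedge\nabla\tilde u)\otimes\theta^2$ is independent of $\theta$. It defines a global section of
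\[
\det(F^*V_0)\otimes\omega_{C'}^{3},
\]
a line bundle of degree $6g-6$. Near $s_1'$ this section is given by $u_1\,du_2/dt-u_2\,du_1/dt$, so it vanishes to order at least $r-1>6g-6$. It is therefore zero.

It follows that the line subbundle of $F^*V_0$ generically spanned by $u$ is preserved by $\nabla$. By Cartier descent \cite[Theorem 5.1]{Katz}, it equals $F^*N$ for a line subbundle $N\subset V_0$. Since $u$ is a non-zero section of $F^*N\otimes\omega_{C'}$, we have
\[
p\deg N+2g-2\geq0 .
\]
As $p>2g-2$, this gives $\deg N\geq0$, and so $\deg N=0$ by Lemma \ref{lem:curve}(1).

Let $a_1e_1+a_2e_2$ generate $N$ at $s_i$. Then $u_1=h\,F^*a_1$, where $h$ is a local equation for the zero divisor of $u$ as a section of $F^*N\otimes\omega_{C'}$. This divisor has degree $2g-2<r$, so $t^r\mid u_1$ forces $a_1(s_i)=0$. Thus the residue vanishes on $N$ at every $s_i$, which means that $N\subset\Omega^1_{Y_0^\circ}|_{C_0}$. This contradicts Lemma \ref{lem:curve}(2).
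\end{proof}

\begin{proof}[Proof of Theorem C]
Let $R=R_b$. Deformations of pointed smooth curves are unobstructed, so $(C',s_1',\ldots,s_m')$ lifts to a smooth projective curve $\mathcal C'$ over $R$ with $m$ disjoint sections. Let $\mathcal S$ be their sum.

By Proposition \ref{prop:vanishing} and \eqref{eq:modification}, we have $\HH^1(C',f_0^*T_{Y_0^\circ})=0$, and the map
\begin{equation}\label{eq:differential}
\HH^0(C',f_0^*T_{Y_0^\circ})\longrightarrow\HH^0\big(f_0^*\OO(\Delta_0)|_{(p-r)S}\big)
\end{equation}
is surjective. The vanishing shows that $\Hom_R(\mathcal C',Y^\circ_R)$ is smooth over $R$ at $[f_0]$.

Pulling back the equation of $\Delta$ and restricting it to $(p-r)\mathcal S$ defines a section of a vector bundle of rank $m(p-r)$ on this scheme. The section vanishes at $[f_0]$, and its differential there along the special fibre is \eqref{eq:differential}. Its zero scheme is therefore smooth over $R$ at $[f_0]$, and by Hensel's Lemma it has an $R$-point through $[f_0]$.

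Base change along $R\subset\CC$ gives a morphism $f$ from a smooth complex curve of genus $g$ to $Y^\circ$. Its image is not contained in $Z$, because the image of $f_0$ is not contained in $Z_0$. Moreover
\[
\deg f^*\Delta=pm\qquad\text{and}\qquad f^*\Delta\geq(p-r)\mathcal S_\CC .
\]
The difference $f^*\Delta-(p-r)\mathcal S_\CC$ has degree $rm$, so $|f^{-1}(\Delta)|\leq(r+1)m$. As $g$, $m$ and $r$ do not depend on $p$, the theorem follows by letting $p$ tend to infinity.
\end{proof}

\section{Surfaces not of log general type}

We first collect the cases with trivial canonical bundle.

\begin{Proposition}\label{prop:trivialK}
Let $X$ be a complex abelian surface or projective K3 surface, and let $L$ be a big and nef divisor. Let $T\subset X$ be the union of a finite set $\Sigma$ and all the curves orthogonal to $L$. Then $(X,T)$ satisfies \textup{(N)}.
\end{Proposition}

\begin{proof}
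Suppose that $X$ is abelian. Then $L$ is ample and $T=\Sigma$. Fix a smooth curve $C\subset X$ and consider the morphisms $z\mapsto nz+a$ on $C$. For general $a\in X$ the image misses $\Sigma$ and is not contained in a given proper closed subset. The genus is fixed and the degree is $n^2L\cdot C$, so (N) holds.

Suppose that $X$ is a K3 surface and $L$ is ample, so that again $T=\Sigma$. There is a smooth family $\mathcal E\to U$ of genus one curves over a smooth affine curve, with a dominant morphism $\phi:\mathcal E\to X$ (see \cite{MM} and \cite[Chapter 13, \S2]{Huy}). The pullback of the $2$-form is a non-zero section of $\omega_{\mathcal E}$. This line bundle is trivial on the fibres, so the section vanishes only along finitely many fibres. After shrinking $U$, the morphism $\phi$ is \'etale. Then $\phi^{-1}(\Sigma)$ is finite, and the general fibre has $e_T=0$.

Finally, suppose that $X$ is a K3 surface and $L$ is not ample. Let $f_n$ be given by Theorem B. Since $f_n$ has degree at most three onto its image, the degrees of the images tend to infinity. A given proper closed subset therefore contains $f_n(C_n)$ for only finitely many $n$. If $\mu$ is the number of curves orthogonal to $L$, then
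\[
e_T(f_n)\leq(2+\mu)c\sqrt{d_n}+3|\Sigma| .
\]
The degree of $f_n$ with respect to an ample divisor is at least a fixed positive multiple of $d_n$, so (N) holds.
\end{proof}

\begin{proof}[Proof of Theorem A]
Assume that $K_X+D$ is not big. By Lemma \ref{lem:N}(3) it suffices to show that $(X,D)$ satisfies (N).

If $\kappa(K_X+D)=-\infty$, then by \cite[Theorem 1.1]{KMc} there is a covering family of rational curves on $X$ whose normalisations have at most one point over $D$. These curves have $e_D<0$.

Otherwise, the minimal model program and abundance for log surfaces (see \cite{Fuj,KM}) give a birational morphism $\psi:X\to Y$ with the following properties: $Y$ is projective and klt, the pair $(Y,\Delta)$ with $\Delta=\psi_*D$ is log canonical, and $K_Y+\Delta$ is semiample of Iitaka dimension $0$ or $1$. Let $\Sigma\subset Y$ be the finite set over which $\psi$ is not an isomorphism. It contains the singular points of $Y$, and $D\subset\psi^{-1}(\Delta\cup\Sigma)$. By Lemma \ref{lem:N}(2) it suffices to show that $(Y,\Delta\cup\Sigma)$ satisfies (N).

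Suppose that $\kappa(K_Y+\Delta)=1$. A general fibre $G$ of the Iitaka fibration misses $\Sigma$, and adjunction gives
\[
e_{\Delta\cup\Sigma}(G)\leq2g(G)-2+\Delta\cdot G=(K_Y+\Delta)\cdot G=0 .
\]

Suppose next that $K_Y+\Delta\sim_\QQ0$ and $\Delta\neq0$. Then $K_Y$ is not pseudoeffective, so the $K_Y$-minimal model program ends with a klt Mori fibre space. Each step is crepant for $K_Y+\Delta$, so the pair stays log canonical with $K_Y+\Delta\sim_\QQ0$. Replacing $Y$, $\psi$, $\Delta$ and $\Sigma$ accordingly, we may assume that $Y$ is a Mori fibre space. If the base is a curve, the general fibre $G\cong\PP^1$ misses $\Sigma$ and has $\Delta\cdot G=2$, so $e_{\Delta\cup\Sigma}(G)\leq0$. If the base is a point, then (N) follows from Theorem C.

Suppose finally that $\Delta=0$ and $K_Y\sim_\QQ0$. The index one cover of $Y$ is klt with trivial canonical divisor, so it has Du Val singularities. Its minimal resolution $X'$ is an abelian surface or a K3 surface. Let $h:X'\to Y$ be the induced morphism and $L$ the pullback of an ample divisor. Then $h^{-1}(\Sigma)$ consists of finitely many points and of curves orthogonal to $L$. We conclude by Proposition \ref{prop:trivialK} and Lemma \ref{lem:N}(1).
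\end{proof}

\begin{proof}[Proof of the first Corollary]
Let $S\subset W$ be the closure of the given surface. Choose a resolution $h:X\to S$ such that $D'=h^{-1}(D)_{\mathrm{red}}$ is SNC. The pullback of an ample divisor on $W$ is big. Hence, for curves $C$ outside a proper closed subset of $X$, the degree of $h(C)$ is at least a fixed positive multiple of the degree of $C$, and $e_{D'}(C)=e_D(h(C))$. Thus $(X,D')$ is pseudo-algebraically hyperbolic, and Theorem A applies.
\end{proof}

The curves of Theorem B may meet the exceptional locus, and our bound on their genus grows with the degree. The Kummer example in the introduction shows that one cannot always do as well as genus one. We do not know whether quotients of abelian surfaces are the only exceptions.

\begin{Question}\label{q:cover}
Let $Y$ be a projective K3 surface with Du Val singularities which is not a quotient of an abelian surface. Does a general point of $Y$ lie on a complete curve of geometric genus one contained in the smooth locus?
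\end{Question}

\end{document}
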